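\documentclass{llncs}
\usepackage{amsmath,amssymb,xspace}

\newcommand{\MCPP}{{\sc MCPP}\xspace}
\newcommand{\WPP}{{\sc WPP}\xspace}
\newcommand{\TLF}{{\sc TLF}\xspace}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}

\title{The Mixed Chinese Postman Problem: Approximation within $\sqrt2$ and Hardness with Two Odd Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The Mixed Chinese Postman Problem (MCPP) asks for a cheapest closed walk that uses every edge and every arc of a mixed graph. In the more general Windy Postman Problem (WPP), the cost of an edge depends on the direction of travel. Raghavachari and Veerasamy gave $3/2$-approximation algorithms for both problems in 1999. We give a deterministic polynomial-time algorithm for both with ratio $79/56+\eps$, which is less than $\sqrt2$ for small $\eps$. The guarantee holds against the standard linear relaxation with odd-cut inequalities. If every odd cut has at least $k$ edges, we obtain ratio $1+4/k+\eps$. On the negative side, we show that MCPP is NP-hard on unweighted graphs with exactly two vertices of odd degree, whereas the case of no such vertices is known to be polynomial. This answers the question of van Bevern {\em et al.} on the parameterization by the number of odd vertices, which was left open by Gutin, Jones and Wahlstr\"om.
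\end{abstract}

\section{Introduction}

A {\em mixed graph} has undirected edges and directed arcs. A {\em tour} is a closed walk that respects the directions of the arcs and uses every edge and every arc. A vertex is {\em odd} if it meets an odd number of edges and arcs in total. We consider the following two problems.

\begin{quote}
\fbox{~\begin{minipage}{0.9\textwidth}
{\sc Mixed Chinese Postman Problem (MCPP)}

\emph{Instance:} A strongly connected mixed graph with nonnegative rational weights on its edges and arcs.

\emph{Output:} A tour of least weight.
\end{minipage}~}
\end{quote}

\begin{quote}
\fbox{~\begin{minipage}{0.9\textwidth}
{\sc Windy Postman Problem (WPP)}

\emph{Instance:} A loopless graph $G=(V,E)$ in which each edge $e$ has a reference direction, a cost $c^+_e\in\mathbb Q_{\ge0}$ for travel in that direction, and a cost $c^-_e\in\mathbb Q_{\ge0}\cup\{\infty\}$ for travel against it. We assume that some tour has finite cost and that $G$ is connected.

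\emph{Output:} A tour of least cost.
\end{minipage}~}
\end{quote}

\MCPP is the case of \WPP in which $c^-_e\in\{c_e^+,\infty\}$ for all $e$. In \WPP we call $e$ an {\em arc} if $c_e^-=\infty$.

\MCPP is NP-hard \cite{Papa}. It is polynomial when there are no odd vertices \cite{EJ}, and so is \WPP \cite{Win}. Frederickson \cite{Fred} gave a $5/3$-approximation for \MCPP, and Win \cite{Win} gave a $2$-approximation for \WPP. Raghavachari and Veerasamy \cite{RVmixed,RVwindy} lowered both ratios to $3/2$. These are the best published ratios that we know of; see \cite{CLR} for a recent account. The undirected Rural Postman Problem has recently been approximated below $3/2$ \cite{Li}, but that result rests on symmetric costs.

The parameterized complexity of \MCPP has also been studied. The problem is fixed-parameter tractable (FPT) in the number of edges \cite{vB} and in the number of arcs \cite{GJS}. Gutin, Jones and Wahlstr\"om \cite{GJW} proved that it is W[1]-hard for pathwidth and FPT for tree-depth. Their paper ends with the remaining question of van Bevern {\em et al.} \cite{vB}: is \MCPP FPT in the number of odd vertices?

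In this paper we determine how hard odd vertices make the problem when it must be solved exactly, and we show that they cost much less than a factor $3/2$ when it may be solved approximately. On the negative side, {\bf two odd vertices already make unweighted \MCPP NP-hard} (Theorem~\ref{thm:hard}). So, unless P${}={}$NP, this parameterization is not even in XP.

Our main result is positive: {\bf \WPP and \MCPP have a deterministic polynomial-time $(79/56+\eps)$-approximation} for every fixed $\eps>0$ (Theorem~\ref{thm:main}). Here $79/56=1.4107\ldots<\sqrt2$. The same method gives {\bf ratio $1+4/k+\eps$ when every odd cut has at least $k$ edges} (Theorem~\ref{thm:conn}).

The usual way to deal with odd vertices is to duplicate a set of edges and arcs that makes all degrees even. Duplicating a cheap arc can be very expensive, since the extra traversal must be completed to a directed cycle, and in the worst case one pays for a second copy of the whole flow. We correct parity {\em fractionally} instead. We perturb the all-ones vector by a small real amount on each edge, so that it becomes a circulation modulo $2$. A moderately scaled solution of the linear relaxation has enough room to absorb this perturbation. Two minimum-cost flow computations then turn it into a tour.

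Such perturbations belong to the theory of modulo orientations \cite{Tho,LTWZ}. The sharp existence theorem is due to Jafari \cite{Jafari}, who builds on a lemma of Alon, Buci\'c and Davies. He shows that $q$ edge-disjoint spanning trees suffice to realize any compatible prescription of outdegrees modulo $q$, and he leaves efficient construction open. We need a polynomial-time version that assumes connectivity only across odd cuts, and we include a full proof of an approximate version of this kind.

The paper is arranged as follows. This section ends with notation and standard facts. Section~\ref{sec:tlf} introduces an intermediate flow problem and proves it NP-hard, and Section~\ref{sec:red} reduces it to \MCPP. Section~\ref{sec:parity} gives the algorithm for fractional parity correction, and Section~\ref{sec:round} derives the approximation algorithms from it. These two sections do not depend on Sections~\ref{sec:tlf} and~\ref{sec:red}. Open problems appear in Section~\ref{sec:disc}.

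\paragraph{Cuts and Flows.}
Graphs may have parallel edges, and every edge has a reference direction. For an edge $e$ from $u$ to $v$, put $\chi_e=\one_u-\one_v$. The {\em boundary} of $f\in\mathbb R^E$ is $\partial f=\sum_e f_e\chi_e$, and $f$ is a {\em circulation} if $\partial f=0$. Congruences between real vectors are coordinatewise; for example, $a\equiv b \pmod 2$ means that $a-b$ has even integer entries. We write $y^+=\max\{y,0\}$ and $f(F)=\sum_{e\in F}f_e$.

For $S\subseteq V$, the cut $\delta(S)$ is the set of edges with exactly one end in $S$. Given $T\subseteq V$ of even size, $\delta(S)$ is a {\em $T$-cut} if $|S\cap T|$ is odd. An {\em odd cut} is a cut with an odd number of edges. If $T$ is the set of odd vertices, then the $T$-cuts are exactly the odd cuts.

By Euler's theorem, a collection of traversals in a connected graph can be arranged into a tour if it covers all edges and arcs and enters each vertex as often as it leaves it. We also use the integrality of network flows (see \cite{Sch}) in the following form.

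\begin{proposition}\label{prop:flow}
Let $y\in\mathbb Q^E$ have integral boundary, and let $g_e$ be a rational affine function for each $e\in E$. In polynomial time one can find $y'\in\mathbb Z^E$ with $\partial y'=\partial y$, $\lfloor y_e\rfloor\le y'_e\le\lceil y_e\rceil$ for all $e$, and $\sum_e g_e(y'_e)\le\sum_e g_e(y_e)$.
\end{proposition}

\paragraph{Electrical Networks.}
Consider a connected loopless graph with {\em conductances} $\lambda_e>0$. Let $L=\sum_e\lambda_e\chi_e\chi_e^\top$ be its Laplacian and $L^\dagger$ the pseudoinverse of $L$. The {\em effective resistance} of $e$ is $R_e=\chi_e^\top L^\dagger\chi_e$. We use two classical facts (see \cite{LP}).
\begin{itemize}
\item (Thomson) If the entries of $x\in\mathbb R^V$ sum to zero, then $\psi_e=\lambda_e\chi_e^\top L^\dagger x$ defines a vector with boundary $x$, and $x^\top L^\dagger x=\min\{\sum_e\psi_e^2/\lambda_e:\partial\psi=x\}$. In particular, $R_e\ge 1/\lambda(E)$.
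\item (Kirchhoff) If each spanning tree is weighted by the product of its conductances, then the trees containing $e$ make up the fraction $\lambda_eR_e$ of the total weight.
\end{itemize}
In a disconnected graph, $R_e$ is computed in the component of $e$.

\section{Two-Lane Flow Problem}\label{sec:tlf}

In our intermediate problem every arc has capacity two, and we pay for the arcs that are exactly half full.

\begin{quote}
\fbox{~\begin{minipage}{0.9\textwidth}
{\sc Two-Lane Flow (TLF)}

\emph{Instance:} A weakly connected digraph $D=(U,A)$; distinct vertices $s_1,t_1,s_2,t_2$; positive integer penalties $p_a$ for $a\in A$ and a positive integer budget $B$, all in unary.

\emph{Output:} A vector $x\in\{0,1,2\}^A$ such that $\partial x=(\one_{s_1}-\one_{t_1})+2(\one_{s_2}-\one_{t_2})$ and $\sum_{a:x_a=1}p_a\le B$, if there is one.
\end{minipage}~}
\end{quote}

The following proof uses the variable lobes of Even, Itai and Shamir \cite{EIS}. The budget forces one of two disjoint paths to be a shortest path, as in a problem of Eilam-Tzoreff \cite{ET}.

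\begin{theorem}\label{thm:tlf}
Deciding whether an instance of \TLF has a solution is NP-hard.
\end{theorem}

\begin{proof}
Take a CNF formula with $n$ variables and nonempty clauses $C_1,\dots,C_m$. For each literal $\ell$, create a directed path
\[
a_{\ell,m}\,b_{\ell,m}\,a_{\ell,m-1}\,b_{\ell,m-1}\cdots a_{\ell,1}\,b_{\ell,1},
\]
called the {\em lobe} of $\ell$. Note that the indices decrease along it. For the $i$th variable, add vertices $u_i,v_i$, and add the arcs $u_ia_{\ell,m}$ and $b_{\ell,1}v_i$ for both of its literals $\ell$. Add the arcs $v_iu_{i+1}$ for $i<n$. All arcs so far are {\em cheap} and have penalty $1$.

Put $s_1=u_1$, $t_1=v_n$ and $B=2n(m+1)-1$. Even if directions are ignored, every $s_1$--$t_1$ path of cheap arcs is a directed path with exactly $B$ arcs. It uses one lobe of each variable and all the arcs $v_iu_{i+1}$.

Now add vertices $s_2=c_0,c_1,\dots,c_m=t_2$. For each $j$ and each $\ell\in C_j$, add the arcs $c_{j-1}a_{\ell,j}$ and $b_{\ell,j}c_j$ with penalty $B+1$.

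Suppose that the formula has a satisfying assignment. Send one unit from $s_1$ to $t_1$ through the lobes of the false literals. For each $j$, choose a true literal $\ell\in C_j$ and send two units along $c_{j-1}a_{\ell,j}b_{\ell,j}c_j$. This is a solution of penalty $B$.

Conversely, let $x$ be a solution. The arcs with $x_a=1$ are cheap, and they form a subgraph whose only vertices of odd degree are $s_1$ and $t_1$. This subgraph contains an $s_1$--$t_1$ path $P$. As $P$ exhausts the budget, it is the whole subgraph. Hence $x-\one_P$ is a nonnegative flow from $c_0$ to $c_m$ that vanishes on $P$, and there is a directed $c_0$--$c_m$ path $Q$ that is arc-disjoint from $P$. Declare a literal true if $P$ avoids its lobe.

Fix a clause $C_j$. Let $c_{j'}$ be the first vertex of $Q$ in $\{c_j,\dots,c_m\}$, and let $c_{i-1}$ be the last $c$-vertex before it on $Q$. Then $i\le j\le j'$. From $c_{i-1}$, the path $Q$ moves to $a_{\ell,i}$ for some $\ell\in C_i$. It cannot visit any $v_r$, because all arcs leaving $v_r$ lie on $P$. So it follows the lobe of $\ell$ and leaves it at $b_{\ell,j'}$, which gives $j'\le i$. Thus $i=j=j'$ and $Q$ uses the arc $a_{\ell,j}b_{\ell,j}$. It follows that $\ell$ is a true literal of $C_j$.
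\qed
\end{proof}

\section{Reducing \TLF to \MCPP}\label{sec:red}

Fix an instance of \TLF. Following \cite{GJW}, we use {\em heavy} arcs, which no cheap tour can traverse twice. We give them weight $M=2|A|+B+1$. The point of the gadget below is that all of its degrees are even.

\medskip
{\bf For an arc $uv$ of $D$ with penalty $p$:} replace it by two new vertices $y,z$ together with
\begin{itemize}
\item an undirected edge $\{u,y\}$ of weight $p$;
\item arcs $yz$ and $vz$ of weight $1$;
\item one heavy arc $uy$, one heavy arc $zy$, and three heavy arcs $zv$.
\end{itemize}
The gadget is strongly connected, and $u,y,z,v$ have degrees $2,4,6,4$ in it.

\medskip
{\bf For the terminals:} add one heavy arc $t_1s_1$ and two heavy arcs $t_2s_2$.

\medskip
The resulting mixed graph $G$ is strongly connected, and its only odd vertices are $s_1$ and $t_1$. Let $W=(5|A|+3)M+4|A|+p(A)+B$.

\begin{lemma}\label{lem:red}
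$G$ has a tour of weight at most $W$ if and only if the instance of \TLF has a solution.
\end{lemma}

\begin{proof}
A tour that repeats a heavy arc has weight at least $(5|A|+4)M+2|A|+p(A)>W$. So we consider only tours that use each heavy arc exactly once.

In the gadget of an arc $a=uv$, let $x_a+1$ be the number of traversals of $yz$. Balance at $z$ holds exactly when $vz$ is traversed $3-x_a$ times. Both arcs must be used, so $x_a\in\{0,1,2\}$. Balance at $y$ holds exactly when the net number of traversals from $u$ to $y$ on the undirected edge is $x_a-1$. For $x_a\in\{0,2\}$ one traversal of this edge suffices, and for $x_a=1$ two are necessary and sufficient. The least weight spent in the gadget is therefore $5M+4+p_a$, plus another $p_a$ if $x_a=1$.

The net outflow in the gadget is $1+(x_a-1)=x_a$ at $u$, and $(3-x_a)-3=-x_a$ at $v$. Taking the three terminal arcs into account, the vertices of $U$ are balanced exactly when $x$ has the boundary required by \TLF. For every such $x$, the least weight of a corresponding tour is $W-B+\sum_{a:x_a=1}p_a$.
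\qed
\end{proof}

\begin{theorem}\label{thm:hard}
\MCPP is NP-hard on simple mixed graphs that have unit weights and exactly two odd vertices.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:tlf} and Lemma~\ref{lem:red}, it remains to remove the weights, which are polynomially bounded. Replace every arc of weight $w$ by a directed path with $w$ arcs, and every edge of weight $w$ by an undirected path with $w$ edges. A tour has the same net flow on all members of such a path. For a given net flow, the least cost of covering the path equals that of covering the original arc or edge. So the optimum does not change. The new vertices have degree two, and the graph is simple because all heavy arcs have been subdivided.
\qed
\end{proof}

\section{Fractional Parity Correction}\label{sec:parity}

In this section we prove the following theorem.

\begin{theorem}\label{thm:parity}
Fix a rational $\eps\in(0,1]$. Let $G=(V,E)$ be a loopless graph, let $T\subseteq V$ have even size, and let $h\in\mathbb Q_{\ge0}^E$. Suppose that every $T$-cut $C$ satisfies $h(C)\ge2$ or contains an edge with $h_e\ge1$. Then one can find in polynomial time a vector $\varphi\in\mathbb Q^E$ with
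\[
\partial\varphi\equiv\one_T\pmod 2\qquad\text{and}\qquad|\varphi_e|\le\min\{1,\,h_e+\eps\}\quad\text{for all }e\in E.
\]
\end{theorem}

Throughout the section we use the constants
\[
\eta=\eps/21,\quad q=\lceil5/\eps\rceil,\quad K=\lceil(1+\eta)^3q\rceil,\quad N=\lceil K/\eta^2\rceil,\quad \Lambda=(1+\eta)^N .
\]
We first show that a dense graph has a subgraph on which any boundary can be realized modulo $2q$ with values in $\{-1,0,1\}$. We then contract such subgraphs and split off vertices of low degree.

\subsection{Flexible Subgraphs}

Call a connected graph $F$ with at least one edge {\em flexible} if it is given with conductances $\lambda_e\in[1,\Lambda]$ such that $\lambda_eR_e\le(1+\eta)^2/K$ for all its edges. Choosing conductances to control the quantities $\lambda_eR_e$ is a familiar device; see Asadpour {\em et al.} \cite{Asad}. By allowing edges to be deleted, we keep the conductances within a constant range.

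\begin{lemma}\label{lem:find}
In a loopless graph with $n\ge1$ vertices and $m\ge Kn$ edges, a flexible subgraph can be found in polynomial time.
\end{lemma}

\begin{proof}
Start with $\lambda_e=\Lambda$ on every edge. While some edge has $\lambda_eR_e>(1+\eta)^2/K$ in the current graph, divide $\lambda_e$ by $1+\eta$ if $\lambda_e>1$, and delete $e$ if $\lambda_e=1$. There are at most $m(N+1)$ steps. If an edge survives, then its component is flexible.

Let $Z$ be the sum, over the maximal forests of the current graph, of the product of their conductances. We always have $Z\ge1$, and initially
\[
Z\le2^m(1+\eta)^{Nn}\le\exp(m\ln2+\eta Nm/K).
\]
By Kirchhoff's theorem, a division multiplies $Z$ by
\[
1-\lambda_eR_e\frac{\eta}{1+\eta}\le\exp\bigl(-\eta(1+\eta)/K\bigr).
\]
A deletion does not increase $Z$. Indeed, if $e$ is not a bridge then some terms disappear, and if it is a bridge then every term loses the factor $\lambda_e=1$. If all edges were deleted, there would have been $mN$ divisions, and we would get $Z\le\exp(m(\ln2-\eta^2N/K))<1$, a contradiction.
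\qed
\end{proof}

The next proof takes a local optimum of a quadratic form, in the spirit of Bang's solution of the plank problem \cite{Bang}. For graphs with $q$ edge-disjoint spanning trees, the existence of a vector $\psi$ as below follows from Jafari's results \cite{Jafari}.

\begin{lemma}\label{lem:absorb}
Let $F$ be flexible with vertex set $W$, and let $b\in\mathbb Z^W$ satisfy $b(W)\equiv0\pmod{2q}$. In polynomial time one can find $\psi\in\{-1,0,1\}^{E(F)}$ with $\partial\psi\equiv b\pmod{2q}$.
\end{lemma}

\begin{proof}
Reduce the entries of $b$ into $[0,2q)$, and subtract their sum from one of them. This gives $x\equiv b\pmod{2q}$ with $x(W)=0$ and $\|x\|_1\le4q|W|$. Let $Q(x)=x^\top L^\dagger x$. Routing $x$ along a spanning tree shows that $Q(x)\le|W|\,\|x\|_1^2$. For each edge $e$,
\[
Q(x\pm2q\chi_e)=Q(x)\pm4q\,\chi_e^\top L^\dagger x+4q^2R_e .
\]
While some edge satisfies $|\chi_e^\top L^\dagger x|>(1+\eta)qR_e$, replace $x$ by the better of the two vectors $x\pm2q\chi_e$. This preserves $x$ modulo $2q$, and it lowers $Q(x)$ by at least $4\eta q^2R_e\ge4\eta q^2/(\Lambda|E(F)|)$. As $Q\ge0$, the process stops after polynomially many steps.

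At that point the vector $\psi'_e=\lambda_e\chi_e^\top L^\dagger x$ has boundary $x$, and
\[
|\psi'_e|\le(1+\eta)q\,\lambda_eR_e\le(1+\eta)^3q/K\le1 .
\]
Round $\psi'$ to an integer vector by Proposition~\ref{prop:flow}.
\qed
\end{proof}

\subsection{From Flexible Subgraphs to $T$-Cuts}

Call a pair $(H,T)$ {\em admissible} if $H$ is a loopless graph with all degrees even, $T\subseteq V(H)$ has even size, and every $T$-cut has at least $2K$ edges. To {\em split off} two edges $va,vb$ is to replace them by an edge $ab$, or simply to delete them if $a=b$. We use the following theorem of Lov\'asz \cite{Lov}. If all degrees are even and $v$ is not isolated, then some two edges at $v$ can be split off without changing the local edge-connectivity between any two vertices other than $v$.

\begin{lemma}\label{lem:split}
Let $(H,T)$ be admissible, and let $v\notin T$ be a vertex that is not isolated. In polynomial time one can find two edges at $v$ whose splitting off leaves the pair admissible.
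\end{lemma}

\begin{proof}
Call two vertices equivalent if their local edge-connectivity is at least $2K$. We claim that all $T$-cuts have at least $2K$ edges if and only if every equivalence class meets $T$ in an even number of vertices.

The ``if'' part holds because each side of a smaller cut is a union of classes. For the converse, take a Gomory--Hu tree (see \cite{Sch}). The classes are the components that remain after deleting the tree edges of value less than $2K$. Each such edge defines a cut with fewer than $2K$ edges, so both sides of this cut meet $T$ evenly. The complement of a class is a disjoint union of such sides, and the claim follows.

Thus admissibility of an even graph depends only on the local edge-connectivities between vertices of $T$. Lov\'asz's theorem gives a pair of edges that preserves them, and we find it by testing all pairs with maximum flows.
\qed
\end{proof}

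\begin{lemma}\label{lem:discrete}
If $(H,T)$ is admissible, then one can find in polynomial time a vector $\psi\in\{-1,0,1\}^{E(H)}$ with $\partial\psi\equiv q\one_T\pmod{2q}$.
\end{lemma}

\begin{proof}
If $T=\emptyset$, return $\psi=0$. Otherwise we make one recursive call on an admissible pair with a smaller value of $|V(H)|+|E(H)|$.

Suppose first that some vertex $v$ has degree less than $2K$. Then $v\notin T$. If $v$ is isolated, delete it. If not, split off two edges $va,vb$ by Lemma~\ref{lem:split} and solve the new instance. Send the flow of the new edge $ab$ along the path $avb$, or put zero on both edges if $a=b$.

Suppose now that all degrees are at least $2K$, so that $|E(H)|\ge K|V(H)|$. By Lemma~\ref{lem:find} we find a flexible subgraph $F$, with vertex set $W$, say. Contract $W$ to one vertex and delete the loops. Make the new vertex a member of $T$ if and only if $|W\cap T|$ is odd. The degrees are still even and each new $T$-cut is an old one, so the new pair is admissible.

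Let $\psi$ be a solution for the new pair, extended by zero to the edges inside $W$. It has the right boundary modulo $2q$ outside $W$. The restriction $b$ of $q\one_T-\partial\psi$ to $W$ satisfies $b(W)\equiv0\pmod{2q}$, by the congruence at the contracted vertex. Lemma~\ref{lem:absorb} now supplies the values on $E(F)$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:parity}]
Put $h'_e=2$ if $h_e\ge1$, and $h'_e=h_e$ otherwise. Then $h'(C)\ge2$ for every $T$-cut $C$. Form $H$ by replacing each edge $e$ with $2\lceil Kh'_e/2\rceil$ parallel copies. The pair $(H,T)$ is admissible. Take $\psi$ from Lemma~\ref{lem:discrete}, and let $\varphi_e$ be the sum of $\psi$ over the copies of $e$, divided by $q$. Then $\partial\varphi\equiv\one_T\pmod2$.

We have $(1+\eta)^3\le1+7\eta=1+\eps/3$. So if $h_e<1$, then
\[
|\varphi_e|\le\frac{Kh_e+2}{q}\le h_e+\frac{\eps}{3}+\frac3q\le h_e+\eps .
\]
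Finally, add an even integer to each $\varphi_e$ to bring it into $[-1,1]$. This preserves the congruence and does not increase $|\varphi_e|$.
\qed
\end{proof}

\section{Positive Result: Rounding the Linear Relaxation}\label{sec:round}

Fix an instance of \WPP, and let $T$ be its set of odd vertices. Let $x_e^+$ and $x_e^-$ count the traversals of $e$ in the two directions; here the superscripts indicate directions. Write $f=x^+-x^-$ and $t=x^++x^-$. We use the convention $\infty\cdot0=0$. The standard relaxation \cite{Win,GW} minimizes $c(x)=\sum_e(c_e^+x_e^++c_e^-x_e^-)$ subject to
\begin{align}
&x^+,x^-\ge0,\qquad x^-_e=0\text{ on arcs},\qquad \partial f=0,\qquad t_e\ge1\text{ for all }e,\label{eq:lp}\\
&t(C)\ge|C|+1\quad\text{for every odd cut }C.\label{eq:odd}
\end{align}
Every tour of finite cost satisfies (\ref{eq:odd}), because it crosses each cut an even number of times. Separating (\ref{eq:odd}) amounts to finding a minimum $T$-cut for the capacities $t_e-1$, which can be done in polynomial time \cite{PR}. So an optimal solution can be computed by the ellipsoid method.

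\subsection{Lifting a Parity Correction to a Tour}

For $z\in\mathbb R$, define
\[
\beta(z)=\begin{cases}0&\text{if }z\ge1,\\1-z&\text{if }0\le z\le1,\\1&\text{if }-1\le z\le0,\\-z&\text{if }z\le-1,\end{cases}
\qquad
\tau(z)=z+2\beta(z)=2-|z|+2(|z|-1)^+ ,
\]
and $\cost_e(z)=c_e^+(z+\beta(z))+c_e^-\beta(z)$.

For an integer $z$, the cheapest way to cover $e$ with net flow $z$ uses $\beta(z)$ backward traversals and $\tau(z)$ traversals in all. So an integer circulation $z$ yields a tour of cost $\sum_e\cost_e(z_e)$. Note that $\beta$ is nonincreasing and is affine between consecutive integers, and that $\tau(-z)=\tau(z)$.

For $u,\varphi\in\mathbb R$, let $X(u,\varphi)$ be the random variable obtained by rounding $u$ down or up to the nearest point of $1+\varphi+2\mathbb Z$, with probabilities chosen so that its mean is $u$. The next lemma reduces the analysis to a single edge. For $\varphi=0$, the first rounding step in its proof is the one that underlies Win's algorithm for graphs with no odd vertices \cite{Win}.

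\begin{lemma}\label{lem:lift}
Let $x$ be a rational solution of (\ref{eq:lp}), and let $\varphi\in\mathbb Q^E$ satisfy $\partial\varphi\equiv\one_T\pmod2$. Let $\kappa,\mu,\gamma$ be positive rationals, and put $\alpha=\mu\kappa+\gamma$. Let $\sigma\in\{-1,1\}$ be uniformly random, and put
\[
Z_e=\mu\,X(\kappa f_e,\sigma\varphi_e)+\gamma f_e .
\]
If $\Ex\,\tau(Z_e)\le\alpha t_e$ for all $e$, then a tour of cost at most $\alpha\,c(x)$ can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}
Since $\Ex Z_e=\alpha f_e$, the hypothesis gives
\[
\Ex\,\beta(Z_e)\le\tfrac{\alpha}{2}(t_e-f_e)=\alpha x_e^-,\qquad
\Ex\,(Z_e+\beta(Z_e))\le\tfrac{\alpha}{2}(t_e+f_e)=\alpha x_e^+ .
\]
In particular, on an arc we always have $\beta(Z_e)=0$, that is, $Z_e\ge1$. Hence $\sum_e\Ex\,\cost_e(Z_e)\le\alpha\,c(x)$. Fix a value of $\sigma$ for which this bound also holds conditionally.

Let $r=\one+\sigma\varphi$, where $\one$ is the all-ones vector on $E$. As $\partial\one\equiv\one_T\pmod 2$, we have $\partial r\equiv0\pmod2$. So $y=(\kappa f-r)/2$ has integral boundary. The possible values of $X(\kappa f_e,\sigma\varphi_e)$ are $r_e+2\lfloor y_e\rfloor$ and $r_e+2\lceil y_e\rceil$. Let $g_e$ be an affine function with
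\[
g_e(j)=\cost_e\bigl(\mu(r_e+2j)+\gamma f_e\bigr)\qquad\text{for }j\in\{\lfloor y_e\rfloor,\lceil y_e\rceil\}.
\]
Then $g_e(y_e)$ is the conditional expectation of $\cost_e(Z_e)$. Take $y'$ from Proposition~\ref{prop:flow}. Since $\partial(r+2y')=\kappa\,\partial f=0$, the vector $z=\mu(r+2y')+\gamma f$ is a circulation. It satisfies $\sum_e\cost_e(z_e)\le\alpha\,c(x)$, and $z_e\ge1$ on arcs.

Each $\cost_e$ is finite and affine on $[\lfloor z_e\rfloor,\lceil z_e\rceil]$. A second application of Proposition~\ref{prop:flow} therefore gives an integer circulation of no greater cost, and hence the required tour.
\qed
\end{proof}

\subsection{General Graphs}

We take $\mu=22/35$ and $\gamma=\kappa/2$, and we write $a=\mu+1/2=79/70$. The value of $\mu$ is chosen so that
\begin{equation}\label{eq:const}
2-\tfrac{15}{16}\mu=\tfrac54a=\tfrac{79}{56}.
\end{equation}

\begin{lemma}\label{lem:edge}
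Let $u\in\mathbb R$ and $s\in[0,1]$. Let $\varphi$ be $s$ or $-s$ with equal probability, and put $Z=\mu X(u,\varphi)+u/2$. Then
\[
\Ex\,\tau(Z)\le a\cdot\max\{5/4,\ 1+s,\ |u|\}.
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $-u$ negates the distribution of $Z$, so we may assume that $u\ge0$. Write $X=X(u,\varphi)$. We have $\Ex\,\tau(Z)=au+2\,\Ex\,\beta(Z)$. We use $1/2\le\mu\le1$ repeatedly.

\medskip
{\bf If $u\ge1+s$:} Then $X\ge1+\varphi\ge1-s$, so $Z\ge(1-s)/2+(1+s)/2=1$. Hence $\Ex\,\tau(Z)=au$.

\medskip
{\bf If $1-s\le u<1+s$:} Put $d=1+s-u$.

Suppose that $\varphi=s$. With probability $d/2$ we have $X=s-1$; then $Z\ge-1$ and $\beta(Z)\le1$. Otherwise $X=s+1$; then $Z\ge(1+s+u)/2\ge1$ and $\beta(Z)=0$.

Suppose that $\varphi=-s$. Then $X\ge1-s$, so $Z\ge(1-s+u)/2=1-d/2\ge0$ and $\beta(Z)\le d/2$.

For both signs the expectation of $\beta(Z)$ is at most $d/2$. Hence $\Ex\,\tau(Z)\le au+d\le a(1+s)$.

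\medskip
{\bf If $u<1-s$:} Now $X=\varphi\pm1$ with probability $(1\pm(u-\varphi))/2$. The two values of $Z$ have opposite signs, because $\mu(1-\varphi)\ge(1-s)/2\ge u/2$. Their absolute values are $\mu\pm(\mu\varphi+u/2)$. So the conditional expectation of $|Z|$ is $\mu+(u-\varphi)(\mu\varphi+u/2)$, and averaging over the sign of $\varphi$ gives
\begin{equation}\label{eq:abs}
\Ex|Z|=\mu+u^2/2-\mu s^2 .
\end{equation}

Next we bound $\Ex(|Z|-1)^+$. Put $\rho=(s-1/4)^+$, so that $\mu(1+s)\le\frac{11}{14}+\mu\rho$. The four outcomes are as follows.
\[
\begin{array}{c|c|c|c|c}
\ \varphi\ &X&\ \Pr(X\mid\varphi)\ &|Z|&\ \text{bound on }(|Z|-1)^+\\ \hline
s&\ \varphi+1\ &(1+u-s)/2&\ \mu(1+s)+u/2\ &(u/2-3/14)^++\mu\rho\\
-s&\varphi-1&(1-u-s)/2&\mu(1+s)-u/2&\mu\rho\\
-s&\varphi+1&\le1&\mu(1-s)+u/2&(u/2-13/35)^+\\
s&\varphi-1&\le1&\mu(1-s)-u/2&0
\end{array}
\]
The first two probabilities sum to $1-s$, and each sign of $\varphi$ has probability $1/2$. Therefore
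\[
2\,\Ex(|Z|-1)^+\le(1-s)\mu\rho+\Bigl(\frac u2-\frac3{14}\Bigr)^++\Bigl(\frac u2-\frac{13}{35}\Bigr)^+ .
\]
The last two terms add up to $\max\{0,\ u/2-3/14,\ u-41/70\}$. This is at most $u^2/2$, since $u^2/2\ge u/2-1/8$ and $u^2/2\ge u-1/2$. Together with (\ref{eq:abs}) we obtain
\[
\Ex\,\tau(Z)=2-\Ex|Z|+2\,\Ex(|Z|-1)^+\le2-\mu+\mu s^2+(1-s)\mu\rho .
\]
If $s\le1/4$, this is at most $2-\frac{15}{16}\mu=\frac54a$ by (\ref{eq:const}). If $s>1/4$, then $s^2=\frac1{16}+\rho(s+\frac14)$, and the bound equals $\frac54a+\frac54\mu\rho$. As $\frac54\mu\le a$, this is at most $a(\frac54+\rho)=a(1+s)$.
\qed
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm for \WPP, and hence for \MCPP, that finds a tour of cost at most $79/56+\eps$ times the optimum of the relaxation (\ref{eq:lp})--(\ref{eq:odd}). In particular, both problems have a $\sqrt2$-approximation algorithm, and the integrality ratio of the relaxation is at most $79/56$.
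\end{theorem}

\begin{proof}
Let $\eps'\in(0,1]$ be a rational with $a\eps'\le\eps$. Compute an optimal solution $x$ of the relaxation, and put
\[
h_e=\tfrac54t_e-1\qquad(e\in E).
\]
Let $C$ be an odd cut. If $|C|\ge3$, then (\ref{eq:odd}) gives
\[
h(C)\ge\tfrac54(|C|+1)-|C|=\tfrac14(|C|+5)\ge2 .
\]
If $C=\{e\}$, then $t_e\ge2$ and so $h_e\ge1$. Thus Theorem~\ref{thm:parity} applies. With $\kappa=5/4+\eps'$, it gives $\varphi$ such that $\partial\varphi\equiv\one_T\pmod2$ and
\[
|\varphi_e|\le\min\{1,\ h_e+\eps'\}\le\min\{1,\ \kappa t_e-1\}.
\]

For each edge $e$, apply Lemma~\ref{lem:edge} with $u=\kappa f_e$ and $s=|\varphi_e|$. Each of $5/4$, $1+s$ and $|u|$ is at most $\kappa t_e$. So the hypothesis of Lemma~\ref{lem:lift} holds with $\gamma=\kappa/2$ and $\alpha=a\kappa\le79/56+\eps$, and that lemma gives the tour.

For ratio $\sqrt2$, take $\eps=0.003$. For the integrality ratio, let $\eps$ tend to $0$.
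\qed
\end{proof}

\subsection{Graphs without Small Odd Cuts}

When all odd cuts are large, the parity correction is small on every edge and the inequalities (\ref{eq:odd}) are not needed.

\begin{theorem}\label{thm:conn}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm with the following guarantee. Given an instance of \WPP in which every odd cut has at least $k\ge3$ edges, it finds a tour of cost at most $1+4/k+\eps$ times the optimum of the relaxation (\ref{eq:lp}).
\end{theorem}

\begin{proof}
We may assume that $\eps\le2/3$ is rational. Put $s=2/k+\eps/2\le1$. Theorem~\ref{thm:parity} with $h_e=2/k$ gives a vector with boundary $\one_T$ modulo $2$ whose entries have absolute value at most $s$. We apply Lemma~\ref{lem:lift} to this vector and an optimal solution of (\ref{eq:lp}), with $\kappa=1+s$, $\mu=1$ and $\gamma=s$. Then $\alpha=1+2s=1+4/k+\eps$.

To check the hypothesis, fix real numbers $f$ and $\varphi$ with $|\varphi|\le s$. Put $u=(1+s)f$, $X=X(u,\varphi)$ and $Z=X+sf$. We must show that $\Ex\,\tau(Z)\le\alpha\max\{1,|f|\}$. By negating $f$ and $\varphi$ if necessary, we may assume that $f\ge0$. Since $\Ex Z=\alpha f$, it suffices to prove that
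\[
2\,\Ex\,\beta(Z)\le(1+2s)(1-f)^+ .
\]

Whenever $X\ge1+\varphi$, we have $Z\ge1-s(1-f)\ge0$, and so $\beta(Z)\le s(1-f)^+$. This settles the case $u\ge1+\varphi$, which includes all $f\ge1$. In the remaining case $f<1$, and $X$ equals $\varphi-1$ with probability $(1+\varphi-u)/2$ and $\varphi+1$ otherwise.

If $\varphi\ge0$, then $\beta(Z)\le1$ at the lower value and $\beta(Z)=0$ at the upper value. Hence $2\,\Ex\,\beta(Z)\le1+s-u=(1+s)(1-f)$.

If $\varphi<0$, then $\beta(Z)\le1-\varphi$ at the lower value. Hence
\[
2\,\Ex\,\beta(Z)\le(1+\varphi-u)(1-\varphi)+2s(1-f)\le(1-u)+2s(1-f)\le(1+2s)(1-f),
\]
as required.
\qed
\end{proof}

The order $1/k$ is best possible for the relaxation (\ref{eq:lp}). For odd $k$, the complete graph on $k+1$ vertices with unit costs has fractional value $|E|$, and its cheapest tour has cost $(1+1/k)|E|$.

\section{Discussion}\label{sec:disc}

We have shown that \MCPP and \WPP can be approximated within a factor less than $\sqrt2$, and that the factor tends to $1$ as the smallest odd cut grows. We have also shown that the polynomial case of \MCPP with no odd vertices \cite{EJ} cannot be extended to two odd vertices unless P${}={}$NP. Together with \cite{GJS,GJW}, this settles the three parameterizations of \MCPP from \cite{vB} that are discussed in \cite{GJW}.

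We do not claim that $79/56$ is optimal. The scaling factor $5/4$ in Theorem~\ref{thm:main} is dictated by odd cuts with three edges, so a separate treatment of these cuts might lower the ratio. The exact integrality ratio of (\ref{eq:lp})--(\ref{eq:odd}) remains open. The constants in our running time are very large, and a practical version of Theorem~\ref{thm:parity} would be useful.

Theorem~\ref{thm:hard} concerns exact solutions, and its instances need not be planar. We therefore ask whether \MCPP has an approximation scheme when the number of odd vertices is bounded, and whether this number is a tractable parameter on planar graphs.

\end{document}
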